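\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\varepsilon}
\def\O{\mathcal O}
\def\H{\mathcal H}
\def\E{\mathcal E}
\def\SS{\mathcal S}
\def\g{\mathfrak g}
\def\k{\mathfrak k}
\def\m{\mathfrak m}
\def\s{\mathfrak s}
\def\r{\mathfrak r}
\def\ad{\operatorname{ad}}
\def\tr{\operatorname{tr}}
\def\pr{\operatorname{pr}}
\newtheorem*{problem}{Problem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rigidity of geodesic flows from Jacobian periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unstable Jacobians of closed geodesics determine a closed negatively curved locally symmetric manifold of dimension at least three, up to homothety, among all closed negatively curved manifolds. We also prove a non-linear version. If a strictly $1/4$-pinched manifold and an arbitrary negatively curved manifold have the same Jacobians, then their geodesic flows are smoothly conjugate after rescaling. These are geometric counterparts of Gogolev's periodic data rigidity theorem on the 3-torus and of the non-linear problem he posed. They need no closeness assumption and use only one number per periodic orbit.
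\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of negative curvature and dimension $n+1\ge 3$. Each non-trivial conjugacy class $\gamma$ in $\pi_1(M)$ contains one closed geodesic. Write $\ell_M(\gamma)$ for its length and $J_M(\gamma)$ for the modulus of the product of the expanding eigenvalues of its linearized Poincar\'e map. An identification of the fundamental groups of two such manifolds $M_1$, $M_2$ induces a H\"older orbit equivalence of their geodesic flows. It can be a $C^1$ diffeomorphism only if $J_{M_1}=J_{M_2}$. When this equality holds we say that $M_1$ and $M_2$ have {\it the same Jacobian periodic data}. We call $M_1$ {\it Jacobian rigid} if, for every such $M_2$, the two geodesic flows become smoothly conjugate after multiplying the metric of $M_2$ by a constant, through a conjugacy which induces the given identification. (Metrics are smooth, and smooth means $C^\infty$.)

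\begin{maintheorem}
Assume that $M_1$ is locally symmetric, or that its sectional curvatures lie in $(-4,-1]$. Then $M_1$ is Jacobian rigid.
\end{maintheorem}

Nothing is assumed about $M_2$ beyond negative curvature. The hypothesis does not mention lengths; proportionality of $\ell_{M_1}$ and $\ell_{M_2}$ is part of the conclusion. In the locally symmetric case the proof gives the following.

\begin{cor}\label{cor_sym}
A closed negatively curved manifold with the Jacobian periodic data of a locally symmetric manifold of dimension at least three is homothetic to it.
\end{cor}

Local marked length spectrum rigidity~\cite{GL} and the Main Theorem yield the next statement.

\begin{cor}
Let $g_1$ be a metric with curvatures in $(-4,-1]$ on a closed manifold of dimension at least three. Every metric which is close enough to $g_1$ in the $C^\infty$ topology and has the same Jacobian periodic data is homothetic to $g_1$.
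\end{cor}

\begin{remark}
The Liouville measure is the equilibrium state of minus the logarithm of the unstable Jacobian. Hence the Jacobian periodic data agree if and only if the boundary map $\partial\tilde M_1\to\partial\tilde M_2$ is not singular with respect to the visual measures~\cite{Led}. So Corollary~\ref{cor_sym} is a statement of Mostow type: the boundary map to a locally symmetric manifold is either singular or induced by a homothety.
\end{remark}

Periodic data rigidity began with the work of de la Llave, Marco and Moriy\'on on the 2-torus~\cite{LMM,L}. Gogolev~\cite{G} proved that periodic eigenvalues locally determine the smooth conjugacy class of a hyperbolic automorphism of the 3-torus with real spectrum. He asked for the non-linear version, and named spectral rigidity in negative curvature as a motivation. Irreducible automorphisms of higher dimensional tori were treated later~\cite{KSW,W}. Gogolev and Rodriguez Hertz~\cite{GRH} showed that Jacobians alone suffice for an open and dense set of perturbations of certain automorphisms.

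For geodesic flows the closest results are the following. Butler~\cite{Bu} obtained the conclusion of Corollary~\ref{cor_sym} from a condition on the whole Lyapunov spectrum of each closed geodesic. Butt, Erchenko, Humbert, Lefeuvre and Wilkinson~\cite{BEHLW}, who call $J_M$ the marked Poincar\'e determinant, proved Corollary~\ref{cor_sym} for metrics close to a hyperbolic metric in dimension three. A recent preprint~\cite{OAI} proves Katok's entropy conjecture, that is, local symmetry when $\log J_M$ is proportional to $\ell_M$. That hypothesis relates two spectra of one metric, while ours compares two metrics and leaves the lengths free. We use nothing from~\cite{OAI} and have not compared the methods. We do not settle the general non-linear case.

\begin{problem}
Is every closed negatively curved manifold of dimension at least three Jacobian rigid?
\end{problem}

The proof attaches to the pair $(M_1,M_2)$ a Lie algebra of formal Hamiltonian vector fields which acts transitively on both spaces of geodesics. Equality of Jacobians becomes a trace identity in this algebra. The identity forces the two isotropy subalgebras to coincide, and a bootstrap argument then gives smoothness. Several ingredients are adapted from other work: non-stationary normal forms~\cite{KS}, expansions of temporal functions in jets of stable and unstable leaves~\cite{TZ,GLRH}, groups generated by Lyapunov dilations~\cite{BEFR}, and characteristic vectors of transitive Lie algebras~\cite{GQS}.

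Section~\ref{sec_2} collects preliminaries. Section~\ref{sec_3} constructs the Lie algebra and proves the Main Theorem for locally symmetric $M_1$. Section~\ref{sec_4} treats pinched metrics.

\section{Preliminaries}\label{sec_2}

Throughout, $M_1$ and $M_2$ have the same fundamental group $\Gamma$ and the same Jacobian periodic data.

\subsection{The space of geodesics}
The universal covers share a boundary sphere $\partial=S^n$ and a space of oriented geodesics $O=\{(\xi,\eta)\in\partial\times\partial:\xi\ne\eta\}$. As the orbit space of the geodesic flow $\phi_i^t$, the set $O$ is a smooth manifold $O_i$. It has a symplectic form $\omega_i$, induced by the differential of the contact form $\alpha_i$. The identity $O_1\to O_2$ is locally bi-H\"older. The sets $\{\xi=const\}$ and $\{\eta=const\}$ are the leaves of the unstable and stable foliations $W^u$, $W^s$. In each $O_i$ these are H\"older Lagrangian foliations with uniformly smooth leaves; their tangent bundles are $E^u$, $E^s$. The {\it flip} $(\xi,\eta)\mapsto(\eta,\xi)$ is smooth and anti-symplectic for both structures.

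\begin{theorem}[\cite{BFL,BCG}]\label{thm_bfl}
If $W^s$ and $W^u$ are smooth foliations of $O_i$, then $M_i$ is locally symmetric.
\end{theorem}

Fix a H\"older orbit equivalence $H$. For a unit vector $z$ of $\tilde M_1$ put $z_t=\phi_1^tz$, and denote its geodesic by $z$ as well. Flow boxes of uniform size at $z$ and at $H(z)$ give charts of $O_1$ and $O_2$ centered at $z$. We choose them measurably, equivariantly and with uniform bounds, and call them {\it the charts at $z$}. The dynamics is the passage from the charts at $z$ to the charts at $z_t$. There are $\kappa,\Lambda>0$ such that, in both structures, this passage expands $W^u$ and contracts $W^s$ at rate at least $\kappa$, and has $C^k$ norm at most $C_ke^{k\Lambda|t|}$. The letter $\theta$ stands for a small H\"older exponent.

``Almost every'' and ``typical'' refer to the Liouville measure of $M_1$. It is ergodic, flip invariant and has product structure on $O$. An object attached to typical geodesics is {\it invariant} if it is measurable and $\Gamma$-equivariant. Given finitely many measurable functions on $SM_1$, we call $t$ a {\it Lusin time} if at $z_t$ they are bounded by a fixed large constant. By the ergodic theorem, the Lusin times of a typical point have density close to $1$ and gaps $o(|t|)$.

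\subsection{Journ\'e's Lemma and bootstrap}
Journ\'e's Lemma~\cite{J} says that a function is smooth if it is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves. The next lemma supplies the uniformity, in the manner of~\cite{L}.

\begin{lemma}\label{lemma_boot}
If the identity $O_1\to O_2$ restricts to a smooth diffeomorphism on almost every unstable leaf, then it is a smooth diffeomorphism. If $E^s\subset TO_1$ is smooth along almost every unstable leaf, then $E^s$ and $E^u$ are smooth.
\end{lemma}

\begin{proof}
Write the map (or the subbundle, as a graph over its value at $z$) along $W^u(z)$ in the charts at $z$. Restrict it to the $\e$-ball and rescale this ball to the unit ball. We get functions $u_z$ with $u_z(0)=0$. By uniform continuity $\delta=\sup_z\|u_z\|_{C^0}\to0$ as $\e\to0$.

Fix $T>0$. For small $\e$ invariance reads $u_{z_T}=G(\e\,\cdot,u_z(\cdot))\circ f$. Here $|Df|\le Ce^{-\kappa T}$, the higher derivatives of $f$ are $O_T(\e)$, all derivatives of $G$ are $O_T(1)$, and $|\partial_uG|\le Ce^{2\Lambda T}$. By interpolation, a product of $m\ge2$ derivatives of $u_z$ of total order $k$ is at most $C\delta^{m-1}\|u_z\|_{C^k}$. The chain rule gives
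$$
\|u_{z_T}\|_{C^k}\le\big(C_ke^{(2\Lambda-k\kappa)T}+C_{k,T}(\delta+\e)\big)\|u_z\|_{C^k}+1 .
$$
For large $k$, choose $T$ and then $\e$ so that the bracket is at most $1/2$. The norms are finite almost everywhere, so by recurrence they are at most $2$ almost everywhere. Typical leaves are dense, so the map (or subbundle) is uniformly smooth along all unstable leaves. The same argument applies to the inverse map, and the flip exchanges the two foliations. Journ\'e's Lemma finishes the proof.
\end{proof}

\subsection{Dynamical densities and the Laplacian}
Fix $i$. Each unstable leaf carries a smooth positive density $\sigma^u$, unique up to a constant, which becomes asymptotically constant in the charts at $z_t$ as $t\to-\infty$. It is given by the usual infinite product of Jacobians. It is uniformly smooth along leaves and, after normalization, H\"older across them. Stable leaves carry similar densities $\sigma^s$.

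Let $D$, $D'$ be Lagrangian discs with densities $\sigma$, $\sigma'$ which meet transversally at one point. Let $\E(D,D')$ be the logarithm of the ratio of $\sigma\otimes\sigma'$ to the symplectic volume at that point. In Darboux coordinates $(x,y)\in\R^n\times\R^n$, suppose that $D=\{y=\nabla S(x)\}$ and $D'=\{x=\nabla U(y)\}$ are close to the coordinate planes, with densities $e^{\nu(x)}|dx|$ and $e^{\mu(y)}|dy|$. Then
\begin{equation}\label{eq_E}
\E(D,D')=\nu(x)+\mu(y)-\log\det\big(I-S''(x)U''(y)\big),
\end{equation}
where $(x,y)$ is the intersection point. For $a\in W^s(z)$ and $b\in W^u(z)$ near $z$ set
\begin{multline*}
\rho_i(a,b)=\E(W^s(b),W^u(a))-\E(W^s(b),W^u(z))\\
-\E(W^s(z),W^u(a))+\E(W^s(z),W^u(z)).
\end{multline*}
This does not depend on the normalization of the densities.

\begin{lemma}\label{lemma_rho}
We have $\rho_1=\rho_2$. The sum $h$ of the positive Lyapunov exponents, measured in the time of $\phi_1$, is the same for both structures.
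\end{lemma}

\begin{proof}
By the Livshits theorem, the logarithmic unstable Jacobians along an orbit segment $[z,z_t]$ and along its $H$-image differ by $u(z_t)-u(z)$, where $u$ is continuous on $SM_1$. This gives the second claim.

Let $v$ and $v'$ be an earlier and a later vector on a geodesic. The value of $\E$ on the two leaves through this geodesic is
$$
\log\frac{\sigma^u}{vol^u}(v)-\log J^u(v,v')+\log\frac{\sigma^s}{vol^s}(v')+c(v'),
$$
where $vol^s$, $vol^u$ are Riemannian volumes on strong leaves and $c$ is continuous on $SM_i$. On the four geodesics which enter $\rho_i$, send $v$ to the past and $v'$ to the future so that vectors on asymptotic geodesics approach each other. In the alternating sum only the terms $\log J^u$ survive in the limit. The values of $u$ cancel in the same way.
\end{proof}

For a function $F$ let $X_F=\sum F_{x_j}\partial_{y_j}-F_{y_j}\partial_{x_j}$ be its Hamiltonian field, $\psi_s$ the flow of $X_F$, and $\{F,G\}=X_FG$. Define
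$$
\Delta_iF(z)=\frac d{ds}\Big|_{s=0}\E\big(\psi_sW^s(z),W^u(z)\big),
$$
where $\psi_s$ pushes the density forward. This is a $\Gamma$-invariant linear operator of second order with continuous coefficients, and it kills constants. Suppose that, to infinite order at the origin, the leaves through the origin are the coordinate planes with constant densities. Then~(\ref{eq_E}) gives
\begin{equation}\label{eq_Delta}
\Delta_iF(0)=\sum_jF_{x_jy_j}(0).
\end{equation}

\subsection{Transitive algebras of formal Hamiltonians}\label{sec_formal}
Let $\O=\R[[x,y]]$, with maximal ideal $\m$, and let $\H=\O/\R$. We identify $V=\m/\m^2$ with the tangent space by $F\mapsto X_F(0)$. A closed Lie subalgebra of $\H$ is {\it transitive} if it maps onto $V$. The leading terms of its elements are then stable under partial derivatives, and each non-zero ideal contains an element with non-zero linear term.

Call $v\in V\otimes\C$ {\it characteristic} if for every $k$ the complexified algebra contains an element with leading term $v^k$. The constant coefficient operators which kill all leading terms form a homogeneous ideal, whose zeros are the characteristic vectors. By the Nullstellensatz, an infinite dimensional transitive algebra has a non-zero characteristic vector.

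Closed subspaces of products of copies of $\H$ are linearly compact. Thus continuous linear maps between them have closed images, continuous linear bijections are homeomorphisms, and closed subspaces of finite codimension are open.

\section{Proof of the Main Theorem}\label{sec_3}

Subsections~\ref{sec_grading}--\ref{sec_algebra} apply to any pair $M_1$, $M_2$. In the first two we fix $i$ and omit it from the notation.

\subsection{The Lyapunov grading}\label{sec_grading}
Let $\O_z$ be the ring of Taylor series at a typical $z$. Let $|F|_{k,t}$ be the norm of the $k$-jet of $F$ in the chart at $z_t$. The Oseledets theorem, applied to jets of every order, gives a decomposition $\O_z=\prod_w\O_z^w$. Here $F$ has {\it weight} $w$ if $|F|_{k,t}\le e^{-wt+o(t)}$ as $t\to\pm\infty$, for all $k$. Weights add under products and Poisson brackets. Every invariant family of subspaces of a jet space is graded, by the Oseledets theorem for the restricted cocycle.

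The equivariant formal Darboux theorem gives Darboux coordinates $x_j$, $y_j$ of weights $-\lambda_j$, $\lambda_j$, where $\lambda_j>0$ are the Lyapunov exponents. We choose them measurably in $z\in SM_1$. Put
$$
A=\sum\lambda_jx_jy_j,\qquad\text{so that}\quad \{A,F\}=wF\ \text{ for } F\in\O_z^w .
$$
The ideals of the leaves through $z$ are invariant, hence graded. So formally $W^s(z)=\{y=0\}$ and $W^u(z)=\{x=0\}$. For the same reason $\sigma^s$ and $\sigma^u$ are homogeneous, hence constant in these coordinates. Thus~(\ref{eq_Delta}) holds at $z$. The flip reverses weights and exchanges $x$ and $y$. By~(\ref{eq_Delta}) and continuity it commutes with $\Delta$.

\subsection{Transport along unstable leaves}
Let $\O_z^{\le w}$ consist of the series whose components have weights at most $w$. Equivalently, $|F|_{k,-t}\le e^{wt+o(t)}$ as $t\to+\infty$, for all $k$. The union $\O_z^u$ of these spaces is contained in $\R[y][[x]]$.

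\begin{lemma}\label{lemma_transport}
Each $F\in\O^u_z$ extends canonically to a smooth field of Taylor series $T_bF$, $b\in W^u(z)$, that is, to a function on the formal neighborhood of the leaf. The maps $T_b$ preserve products and brackets. For typical $b$, $T_b$ maps $\O_z^{\le w}$ bijectively onto $\O_b^{\le w}$.
\end{lemma}

\begin{proof}
Let $F\in\O_z^{\le w}$ and let $F^j$ be its Taylor polynomial of degree $K$ in the chart at $z_{-j}$. In this chart $F^{j+1}-F^j$ vanishes to order $K+1$ at $z$, and its $C^{K+1}$ norm is $O(e^{wj+o(j)})$. A compact piece of $W^u(z)$ lies within $O(e^{-\kappa j})$ of $z$ there. Returning to a fixed chart costs a factor $O(e^{k\Lambda j})$ on $k$-jets.

Hence, given $k$ and $N$, for large $K$ the $k$-jets of $F^j$ converge along the leaf, locally uniformly and with error $O(e^{-Nj})$. The limit does not depend on $K$ and defines $T_bF$. Summing from time $j$ on, we see that the error is $O(e^{-Nj})$ in the chart at $z_{-j}$ as well. Therefore $T_bF$ satisfies the backward growth bound with rate $w$. Also its Taylor polynomials of high degree at $b$, taken in these charts, have $k$-jets at $z$ which converge to that of $F$. So transport from $b$ to $z$ inverts $T_b$. Finally, $(FG)^j-F^jG^j$ and $\{F,G\}^j-\{F^j,G^j\}$ vanish to order $K$ at $z$, with exponential bounds whose rates do not depend on $K$. They disappear in the limit.
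\end{proof}

The extensions $\tilde x$, $\tilde y$ of the coordinates are Darboux coordinates along the whole leaf. Since $x_j$ has negative weight, $\tilde x=0$ on the leaf. Hence $\tilde y\colon W^u(z)\to\R^n$ is a local diffeomorphism, and $T_bF=F(\tilde x,\tilde y)$. The flip gives the corresponding statements for stable leaves.

\subsection{Matching of Laplacians}
From now on $F=(F_1,F_2)$ denotes an element of $\H_{1,z}\times\H_{2,z}$. Weights, brackets and transport are taken componentwise, and $A=(A_1,A_2)$. Put $\mathcal LF=\Delta_1F_1-\Delta_2F_2$, computed for any smooth representatives. Define
$$
\SS_z=\{F:\ \mathcal LF(z')=O(d(z,z')^N)\ \text{ for every }N\}.
$$
For each $N$ the condition involves a finite jet and defines an invariant subspace. Hence $\SS_z$ is closed and graded. It is also flip invariant.

\begin{lemma}\label{lemma_S}
For typical $z$ and typical $b\in W^u(z)$, the map $T_b$ identifies the elements of $\SS_z$ and of $\SS_b$ whose weights are bounded above.
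\end{lemma}

\begin{proof}
By symmetry one inclusion suffices. Let $F\in\SS_z$ have weights at most $w$, with $w\geq 0$. Fix $k$ and $N$, take $K$ large, and define $F^j$ as above. Let $d_j$ be the distance in the first chart at $z_{-j}$. Polynomials of degree $K$ form a finite dimensional space, so at Lusin times $-j$
$$
|\mathcal LF^j(z')|\le Ce^{(w+1)j}d_j(z,z')^N .
$$
Let $d(b,z')=r$ be small. Choose such a $j$ between $c\log(1/r)$ and $2c\log(1/r)$, where $c>0$ is small in terms of $\kappa,\Lambda,\theta$ only. Then $d_j(z,z')=O(e^{-\kappa j})$, so $\mathcal LF^j(z')=O(r^{c(N\kappa-w-1)})$.

Let $P$ be the Taylor polynomial of degree $k$ of $T_bF$ at $b$. The $k$-jet of $F^j-P$ at $b$ is $O(e^{-Nj})$. Its derivatives of order $k+1$ are $O(e^{(w+1+(k+1)\Lambda)j})$ within distance $r^\theta$ of $b$. So $\mathcal L(F^j-P)(z')=O(r^{cN}+r^{\theta k/2-C})$, with $C$ independent of $k$. Since $k$ and $N$ are arbitrary, $T_bF\in\SS_b$.
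\end{proof}

The next proposition is where the equality $\rho_1=\rho_2$ is used.

\begin{prop}\label{prop_A}
For typical $z$ we have $A\in\SS_z$.
\end{prop}

\begin{proof}
{\it Step 1: expansions.} Fix $i$ and a smooth Darboux chart whose Taylor series at $z$ is $(x,y)$. Let $a\in W^s(z)$ and $b\in W^u(z)$ be within $r$ of $z$, and let $z'=W^s(b)\cap W^u(a)$. Describe $W^s(b)$ by $(S,\nu)$ and $W^u(a)$ by $(U,\mu)$ as in~(\ref{eq_E}), with all four functions vanishing at $0$. They have uniformly bounded derivatives. By H\"older continuity and interpolation, all their Taylor coefficients at $0$ are $O(r^\theta)$, with $\theta$ independent of the order.

Expand~(\ref{eq_E}) as a power series in these coefficients. Give a coefficient with multi-index $\beta$ the weight $\beta\cdot\lambda>0$. Moving both discs by the flow of $X_{A_i}$ does not change $\E$. So each monomial has the same weight $w$ in $(S,\nu)$ as in $(U,\mu)$. Let $\E_{i,w}$ be the sum of these monomials. It is a polynomial, and the $w$ form a discrete set. Moving only the first disc replaces $(S,\nu)$ by $(S(e^{s\lambda}x),\nu(e^{s\lambda}x)+sh)$. The last three terms of $\rho_i$ are $O(r^\infty)$. Hence, for every $N$ and all large $w_0$,
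\begin{equation}\label{eq_exp}
\rho_i(a,b)=\sum_{w\le w_0}\E_{i,w}+O(r^N),\qquad
\Delta_iA_i(z')=h+\sum_{w\le w_0}w\,\E_{i,w}+O(r^N).
\end{equation}
Let $\zeta_i(b)$ be the list of coefficients of $W^s(b)$ at $b$ in the transported coordinates $(\tilde x,\tilde y)$. It differs from the list in the smooth chart by $O(r^\infty)$. We evaluate $\E_{i,w}$ on $\zeta_i(b)$ and on the analogous list for $W^u(a)$. Then~(\ref{eq_exp}) still holds. It suffices to show that each $G_w=\E_{1,w}-\E_{2,w}$ vanishes for $(a,b)$ near $(z,z)$.

{\it Step 2: scaling.} Let $\mathcal P^w$ be the finite dimensional space of pairs $P=(P_1,P_2)$ of polynomials of weight $w$. View $P$ as the function $P_1(\zeta_1(b))+P_2(\zeta_2(b))$ on $W^u(z)$. Let $\mathcal N^w$ be the subspace of those $P$ which vanish near $z$. Let $B_t\subset W^u(z)$ be the unit ball of the strong unstable leaf at $z_t$. We claim that, along Lusin times $t\to+\infty$ and uniformly in $P$,
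\begin{equation}\label{eq_scale}
e^{-wt-o(t)}\operatorname{dist}(P,\mathcal N^w)\le\sup_{B_t}|P|\le e^{-wt+o(t)}|P| .
\end{equation}
Indeed, passing to the coordinates $(e^{-\lambda t}x,e^{\lambda t}y)$ multiplies a polynomial of weight $w$ in the coefficients by $e^{wt}$. These coordinates differ from those chosen at $z_t$ by a weight preserving symplectic change, whose jets and inverse jets have size $e^{o(t)}$. Such a change acts on $\mathcal P^w$ with norm and inverse norm $e^{o(t)}$, and it matches the subspaces $\mathcal N^w$. This reduces~(\ref{eq_scale}) to the same inequalities at the point $z_t$ and time zero. There they hold with measurable constants, by finite dimensionality.

{\it Step 3.} Suppose that $w$ is the least weight for which the germ of $G_w$ is not zero. Let $B'_{-t}\subset W^s(z)$ be the unit ball at $z_{-t}$, and let both $t$ and $-t$ be Lusin times. Each $G_{w'}$ is a finite sum of products of a function of $a$ and a function of $b$, both of weight $w'$. Apply~(\ref{eq_scale}) in one variable and then in the other. On $B'_{-t}\times B_t$ we get
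$$
\sup|G_w|\ge e^{-2wt-o(t)},\qquad \sup|G_{w'}|\le e^{-2w't+o(t)}\quad (w'>w).
$$
Both balls have diameter $O(e^{-\kappa t})$ in the charts at $z$. So~(\ref{eq_exp}) and Lemma~\ref{lemma_rho} give $\sum_{w'\le w_0}G_{w'}=O(e^{-N\kappa t})$ on their product. For $N\kappa>2w$ this is a contradiction.
\end{proof}

\subsection{The Lie algebra of the pair}\label{sec_algebra}
Define
$$
\g=\g_z=\{F\in\SS_z:\ \{F,\SS_z\}\subset\SS_z\}.
$$
This is a closed Lie subalgebra. It contains $A$, because $\SS_z$ is graded and contains $A$. Hence it is graded. The family $\g_z$ is invariant and flip invariant. Elements with weights bounded above are dense in $\SS_z$, so by Lemma~\ref{lemma_S} transport identifies such elements of $\g_z$ and $\g_b$.

When $M_1$ is locally symmetric we shrink $\g$. The Killing fields of $\tilde M_1$ act on $O_1$ and form a simple subalgebra $\s\subset\H_{1,z}$ of real rank one. Transvections along $z$ carry the chart at $z$ to the charts at $z_t$, up to bounded distortion. So $A_1$ is their generator and lies in $\s$. The $C^k$ norms of a Killing Hamiltonian in these charts grow at a rate independent of $k$. So its transport is its own Taylor series at $b$. In this case we replace $\g$ by $\g\cap(\s\times\H_{2,z})$, which has all the properties just listed.

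Let $\g_i=\pr_i\g$, and let $\k_i\subset\g$ consist of those $F$ for which $F_i$ has no linear term. Elements of weight zero lie in both $\k_i$.

\begin{prop}\label{prop_g}
The algebras $\g_1$ and $\g_2$ are transitive. If $\k_1=\k_2$ almost everywhere, then the identity $O_1\to O_2$ is a smooth diffeomorphism.
\end{prop}

\begin{proof}
A Hamiltonian with non-positive weights generates a vector field tangent to $W^u(z)$ which is polynomial in $\tilde y$. So the elements of $\g$ of negative weight induce a finite dimensional nilpotent algebra $\mathfrak n$ of polynomial vector fields on $\R^n\times\R^n$. The group $\exp\mathfrak n$ is unipotent, so its orbit $\Sigma$ through the origin is a closed submanifold. We claim that
$$
p(b):=(\tilde y_1(b),\tilde y_2(b))\in\Sigma\qquad\text{for all } b\in W^u(z).
$$
Let $b$ be typical. Transport the element $A$ of $\g_b$ to $z$, and let $Y$ be the vector field it induces on $\R^n\times\R^n$. It vanishes at $p(b)$. Transport preserves the filtration by weights, so $Y$ acts on polynomials of weight $w$ as multiplication by $w$ modulo lower weights. Hence $Y\in X_A+\mathfrak n$. Since $\ad X_A$ is invertible on $\mathfrak n$, the field $Y$ is conjugate to $X_A$ under $\exp\mathfrak n$. The only zero of $X_A$ is the origin, so $p(b)\in\Sigma$. Typical points are dense, which proves the claim.

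Each projection of $\Sigma$ to $\R^n$ is therefore an orbit with non-empty interior. So the values of $\g_i$ at $z$ span $E^u$. By the flip they also span $E^s$, and $\g_i$ is transitive.

If $\k_1=\k_2$, then $\dim\Sigma=n$ and both projections of $\Sigma$ are local diffeomorphisms. So are $\tilde y_1$ and $\tilde y_2$. By the claim, the identity is a smooth diffeomorphism on $W^u(z)$. Now apply Lemma~\ref{lemma_boot}.
\end{proof}

We identify $\g/\k_i$ with the tangent space $V_i$ of $O_i$ at $z$. A superscript $+$ denotes the part of positive weight. Since $\g\subset\SS_z$, we have $\Delta_1F_1(z)=\Delta_2F_2(z)$ for $F\in\g$. By~(\ref{eq_Delta}) this gives
\begin{equation}\label{eq_trace}
\tr(\ad F|V_1^+)=\tr(\ad F|V_2^+)\qquad\text{for $F\in\g$ of weight zero.}
\end{equation}

\subsection{Small representations in rank one}
\begin{lemma}\label{lemma_rep}
Let $\r$ be a simple real Lie algebra of real rank one, graded by a non-zero $\R$-diagonalizable element $Z$. Let $W$ be a representation with $\dim W\le2\dim\r^+$. Then the sum of the positive eigenvalues of $Z$ on $W$ is less than $\tr(\ad Z|\r^+)$.
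\end{lemma}

\begin{proof}
Scale $Z$ so that its positive eigenvalues on $\r$ are $1$ and $2$, with multiplicities $p>0$ and $q\ge0$. Then $\tr(\ad Z|\r^+)=p+2q$. Each non-zero $X\in\r^{-j}$ lies in an $\mathfrak{sl}_2$-triple whose semisimple element is $2Z/j$. So the eigenvalues of $Z$ on $W$ are symmetric about $0$, and they are integers if $q>0$. At most $p+q$ of them are positive, and fewer if $0$ is an eigenvalue.

Let $\mu$ be the largest eigenvalue; we may assume $\mu>0$. If $0\ne v\in W^\mu$, the same triples show that $X\mapsto Xv$ is injective on $\r^{-1}$ and on $\r^{-2}$. Thus $\dim W^{\mu-1}\ge p$ and $\dim W^{\mu-2}\ge q$.

If $\mu<1$ the claim is clear. If $\mu=1$, then $W^0\neq0$ and the sum is less than $p+q$. If $\mu>1$ and $q=0$, or if $\mu>2$, there would be more than $p+q$ positive eigenvalues. There remains the case $\mu=2$, $q>0$. Here $W^0\ne0$, so $\dim W^2+\dim W^1<p+q$. Since $\dim W^1\geq p$, we get $\dim W^2<q$. Adding the two inequalities gives $2\dim W^2+\dim W^1<p+2q$.
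\end{proof}

\subsection{The locally symmetric case}
Normalize the metric so that $\s=\bigoplus_{|w|\le2}\s^w$ with $\s^1\neq0$. The algebra $\g_1\subset\s$ is graded and transitive. So it contains all $\s^w$ with $w\ne0$, and hence equals $\s$. Thus $\k_1=\pr_1^{-1}(\s^0)$. Put $\mathfrak l=\pr_1\k_2$. This is a subalgebra containing $\s^0$. We show that $\mathfrak l=\s^0$.

Each $\s^w$ with $w\neq0$ is zero or an irreducible $\s^0$-module. By ergodicity and the flip, $\dim\mathfrak l^w=\dim\mathfrak l^{-w}$. Also $[\s^1,\s^1]=\s^2$. So if $\mathfrak l\ne\s^0$, then $\mathfrak l$ is $\s$ or $\s^{-2}\oplus\s^0\oplus\s^2$. In both cases the non-zero weight spaces of $\mathfrak l$ generate a simple ideal $\r$ of real rank one which contains $A_1$.

The image of $\k_2$ in $\mathfrak l\times\mathfrak{gl}(V_2)$ is a finite dimensional Lie algebra on which $\ad A$ is diagonalizable. It has a Levi subalgebra stable under $\ad A$~\cite{Mo}, and a simple ideal of this Levi subalgebra projects isomorphically onto $\r$. This makes $V_2$ an $\r$-module, on which $A_1$ acts as $\ad F$ for some $F\in\g$ of weight zero with $F_1=A_1$.

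The map $V_2=\g/\k_2\to\s/\mathfrak l$ is a graded surjection of $\r$-modules. Its kernel $W$ has dimension $2n-\dim\s/\mathfrak l=2\dim\r^+$. By~(\ref{eq_trace}),
$$
\tr(A_1|W^+)=\tr(\ad A_1|\s^+)-\tr(\ad A_1|(\s/\mathfrak l)^+)=\tr(\ad A_1|\r^+).
$$
The left side is at most the sum of the positive eigenvalues of $A_1$ on $W$. This contradicts Lemma~\ref{lemma_rep}.

Thus $\k_2\subset\k_1$. Both have codimension $2n$, so they are equal. By Proposition~\ref{prop_g} the smooth structures of $O_1$ and $O_2$ agree, so $W^s$ and $W^u$ are smooth foliations of $O_2$. By Theorem~\ref{thm_bfl}, $M_2$ is locally symmetric. By Mostow rigidity, the identification of the fundamental groups is induced by a homothety. This proves Corollary~\ref{cor_sym} and the first case of the Main Theorem. \hfill$\square$

\section{Rigidity of pinched metrics}\label{sec_4}

Assume that the curvatures of $M_1$ lie in $(-4,-1]$. By the previous section we may also assume that $M_1$ is not locally symmetric.

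\subsection{The Kanai connection and invariant subbundles}
The bundles $E^s$, $E^u$ of $O_1$ are $C^1$~\cite{HP}. So $O_1$ carries the Kanai connection $\nabla$~\cite{K}. This is a continuous $\Gamma$-invariant connection for which $\omega_1$, $E^s$ and $E^u$ are parallel. Parallel transport of $E^u$ along stable leaves is the derivative of the stable holonomy, and symmetrically for $E^s$.

Each unstable leaf is an affine space for $\nabla$. Indeed, the leaves are Lagrangian, so contracting $\omega_1$ with the parallel sections of $E^s$ along a leaf gives closed parallel 1-forms. Their primitives define a local diffeomorphism to $\R^n$. It is a global diffeomorphism because the flow expands the leaves.

The positive Lyapunov exponents lie in $[1,2)$, so no sum $\pm\lambda_j\pm\lambda_k\pm\lambda_l$ vanishes. Recurrence then gives:
\begin{itemize}
\item[$(*)$] an invariant measurable section of an invariant subquotient of $T^*O_1\otimes T^*O_1\otimes TO_1$ vanishes almost everywhere.
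\end{itemize}
The following is a measurable form of an argument of Foulon~\cite{F}.

\begin{lemma}\label{lemma_sphere}
Let $D\subset TO_1$ be an invariant, flip invariant measurable subbundle. Assume that on almost every stable and unstable leaf it agrees almost everywhere with a smooth subbundle. Then $D=0$ or $D=TO_1$.
\end{lemma}

\begin{proof}
By $(*)$ the second fundamental form of $D$ vanishes, so $D$ is parallel along almost every leaf. It splits as $D^s\oplus D^u$, and by the flip both parts have the same dimension $d$. Suppose that $0<d<n$.

Take two typical unstable leaves, $\partial\setminus\{\xi\}$ and $\partial\setminus\{\xi'\}$. On each, $D^u$ is tangent to a family of parallel affine subspaces. The stable holonomy between the leaves is the identity of $\partial\setminus\{\xi,\xi'\}$. It is $C^1$ and preserves $D^u$ almost everywhere, hence everywhere. Let $f$ be a non-constant affine function on the second leaf which is constant along $D^u$. Then $f$ is constant on each affine subspace of the first family which avoids $\xi'$. These subspaces accumulate at $\xi$, where $f$ is continuous. So $f=f(\xi)$ on a dense set, a contradiction.
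\end{proof}

Let $I=\{F_1:(F_1,0)\in\g\}$, a closed ideal of $\g_1$. We will apply the lemma to subspaces of $V_1$ defined intrinsically by $\g_1$, $I$ and the isotropy subalgebra. They are invariant and flip invariant. We check that they are smooth along leaves.

Choose homogeneous elements $F^{(j)}\in\g$ whose first components have linear terms $x_j$. They have negative weights. So $\exp(s\ad F^{(j)})$ converges on elements with weights bounded above, and it preserves $\g$ and $I$. On first components it is induced by a flow on the formal neighborhood of $W^u(z)$. Composing these $n$ flows gives formal symplectomorphisms from $(O_1,z)$ to $(O_1,b)$, for $b\in W^u(z)$ near $z$. They depend smoothly on $b$, and for typical $b$ they carry $\g_1$ and $I$ at $z$ to $\g_1$ and $I$ at $b$. Hence every intrinsically defined object is smooth along $W^u(z)$ near $z$. By invariance and recurrence it is smooth along the whole leaf. The flip handles stable leaves.

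\subsection{The algebra $\g_1$ is infinite dimensional}
Suppose it is not. We find an intrinsic complement $\mathfrak p$ to the isotropy subalgebra $\k=\pr_1\k_1$.

If $\g_1$ is not semisimple, let $\mathfrak p$ be the last non-zero term of the derived series of its radical. This abelian ideal is transitive by Lemma~\ref{lemma_sphere}. An element of $\mathfrak p\cap\k$ vanishes at $z$ and commutes with a transitive algebra, so it is zero.

If $\g_1$ is semisimple, let $B$ be its Killing form. By Whitehead's lemma, the cocycle $\omega_1(X_F,X_G)(z)$ equals $B(Z,\{F,G\})$ for some $Z\in\g_1$. Its kernel $\k$ is the centralizer of $Z$. Since $\k$ contains the centralizer $\g_1^0$ of the semisimple element $A_1$, the element $Z$ lies in the center of $\g_1^0$. Hence $Z$ is semisimple and $B$ is non-degenerate on $\k$. Take $\mathfrak p=\k^\perp$.

For $v\in V_1$ put $\nabla'_vY=[X_F,Y](z)$, where $F\in\mathfrak p$ and $X_F(z)=v$. This is an invariant measurable connection, smooth along almost every leaf. By $(*)$ it equals $\nabla$. So $E^s$ is parallel for a smooth connection along almost every unstable leaf, and hence smooth along it. By Lemma~\ref{lemma_boot} and Theorem~\ref{thm_bfl}, $M_1$ is locally symmetric, contrary to our assumption.

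\subsection{The isotropy subalgebras coincide}
By Subsection~\ref{sec_formal}, $\g_1$ has non-zero characteristic vectors. Their span is stable under complex conjugation. By Lemma~\ref{lemma_sphere} it is all of $V_1\otimes\C$.

{\it Step 1: $I=0$.} Otherwise $I$ is transitive, by Lemma~\ref{lemma_sphere}. Let $v\ne0$ be characteristic. Bracketing an element with leading term $v^3$ with a suitable element of $I$, we find an element of $I\otimes\C$ with leading term $v^2$. On $I$ we have $\Delta_1F_1(z)=0$. Apply this to the bracket of two such elements, for characteristic $v$ and $v'$. By~(\ref{eq_Delta}) we get
$$
(p-q)(p+q)=0,\qquad p=\sum v_{x_j}v'_{y_j},\quad q=\sum v_{y_j}v'_{x_j},
$$
where $p-q=\{v,v'\}$. Since $\g_1$ is graded, we may replace $v$ by $e^{t\ad A_1}v$. Then $p$ is a sum of decaying exponentials in $t$, and $q$ is a sum of growing ones. The identity $p^2=q^2$ forces $p=q=0$. So the characteristic vectors span an isotropic subspace, a contradiction.

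{\it Step 2.} By Step 1, $\pr_2\colon\g\to\g_2$ is a topological isomorphism. So for large $k$ the open ideal $\mathfrak j=\{F\in\g:F_2\in\m^k\}$ of $\k_2$ is contained in the open subspace $\k_1$. Its image $\pr_1\mathfrak j$ is open in $\g_1$, so it contains $\g_1\cap\m^N$ for some $N$.

Suppose that $F\in\k_2\setminus\k_1$. Choose a characteristic $v$ with $\{F_1,v\}(z)\ne0$, and choose $G\in\mathfrak j\otimes\C$ such that $G_1$ has leading term $v^N$. Then $(\ad F)^{N-1}G$ lies in $\mathfrak j\otimes\C$, and its first component has a non-zero linear term. This contradicts $\mathfrak j\subset\k_1$.

Thus $\k_2\subset\k_1$, and they are equal by codimension. By Proposition~\ref{prop_g}, $O_1=O_2$ as smooth manifolds.

\subsection{Recovering the time}
Gluing local lifts of the identity of $O$ with a partition of unity gives a smooth map $\Phi\colon SM_1\to SM_2$ which covers it. Put $\beta=\Phi^*\alpha_2$, so that $d\beta=\omega_2$. Write $\omega_2=\omega_1(Q\,\cdot,\cdot)$. The tensor $Q$ is smooth, invariant and flip invariant, and by $(*)$ it is parallel. Apply Lemma~\ref{lemma_sphere} to the kernel of $f(Q)$, where $f$ is an irreducible real factor of the characteristic polynomial of $Q$. We get $f(Q)=0$. So either $Q$ is a constant $c$, or $(Q-c)^2=-b^2$ for constants $c$ and $b\neq0$.

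We exclude the second case by Stokes' theorem, as in~\cite{Ham}. Let $\beta'=\beta-c\alpha_1$ and $\omega'=d\beta'$. Then $(\omega_1+t\omega')^n=(1+b^2t^2)^{n/2}\omega_1^n$. So $\omega'\wedge\omega_1^{n-1}=0$, while $\omega'^2\wedge\omega_1^{n-2}$ is a positive multiple of $\omega_1^n$. This contradicts
$$
\int_{SM_1}\alpha_1\wedge\omega'^2\wedge\omega_1^{n-2}=\int_{SM_1}\beta'\wedge\omega'\wedge\omega_1^{n-1}.
$$

Hence $\omega_2=c\,\omega_1$ and $\beta'$ is closed. Since $n\geq2$ we have $\pi_1(SM_1)=\Gamma$. The periods of $\beta'$ form the homomorphism $\gamma\mapsto\ell_{M_2}(\gamma)-c\,\ell_{M_1}(\gamma)$. It takes equal values on $\gamma$ and $\gamma^{-1}$, so it vanishes. Thus $c>0$ and $\beta'=du$ for a smooth function $u$. The map $z\mapsto\phi_2^{-u(z)}\Phi(z)$ pulls $\alpha_2$ back to $c\,\alpha_1$ and covers a diffeomorphism of $O$. It is therefore a smooth diffeomorphism conjugating $\phi_1^t$ to $\phi_2^{ct}$. This completes the proof of the Main Theorem. \hfill$\square$

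\end{document}
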